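\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{strategy}[theorem]{Strategy}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
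\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Lang--Vojta and Arakelov inequalities for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14G05; Secondary: 11J97, 32S65, 13F35}
\keywords{Lang--Vojta conjecture, foliations, Arakelov inequality, Witt vectors}

\begin{abstract}
Let $\cF$ be a singular foliation on a complex projective variety. We prove that, along any algebraic curve tangent to $\cF$ and not contained in an exceptional closed set, every flat subbundle of the logarithmic conormal bundle has degree at most $\eps$ times the degree of the curve. Nothing is assumed about the rank of $\cF$, its singularities, or the genus of the curve. We deduce an Arakelov inequality for arbitrary foliations, a sharp lower bound for the canonical class of algebraic leaves of any dimension, and a Lang--Vojta inequality with an explicit coefficient for the algebraic solutions of a differential equation of any order. On surfaces this coefficient is optimal in orders one, two and three.
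\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Lang--Vojta conjecture}

The Lang--Vojta conjecture predicts that the integral points of a pair $(X,D)$ of log general type are not Zariski dense. Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP} prove cases of it by mapping $X\setminus D$ to moduli spaces of marked curves. Over number fields, proofs of the whole conjecture have since been announced \cite{Alpoge,OpenAI}.

Over function fields, a map to a moduli space gives more than degeneracy. By Arakelov's inequality \cite{Arakelov}, it bounds the degree of a curve by an explicit multiple of its Euler characteristic. A bound of this kind is expected on every pair. Let $X$ be a smooth complex projective variety of dimension $n$, let $D$ be a reduced simple normal crossings divisor, and let $A$ be an ample divisor. For a curve $f\colon C\to X$ not contained in $D$, put
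\[
\deg f=\deg f^*A,\qquad \chi(f)=\max\{0,\ 2g(C)-2+\#f^{-1}(D)\}.
\]

\begin{conjecture}\label{conj}
For every $\eps>0$ there is a proper closed subset $Z\subset X$ such that every curve not contained in $Z$ satisfies
\[
\deg f^*(K_X+D)\le n\,\chi(f)+\eps\deg f .
\]
\end{conjecture}

This is a geometric form of Vojta's general conjecture \cite[Conjecture 5.2.6]{Vojta}, with no bound on the degree of the algebraic points. See also \cite[\S5]{CR}. Autissier, Chambert-Loir and Gasbarri \cite{ACG} showed that the coefficient $n$ cannot be lowered. Their examples are Shimura curves, which are algebraic solutions of a fixed differential equation. In this article we study all curves of that kind, and more generally all curves tangent to a foliation.

\subsection{Geometric results}

Let $\cF$ be a foliation of codimension $q$ on $X$, with arbitrary singularities. If $f\colon C\to X$ is tangent to $\cF$, the forms vanishing on $\cF$ determine a subbundle
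\[
\cN_f\subset f^*\Omega^1_X(\log D)
\]
of rank $q$. It carries the Bott connection, which is meromorphic and may have poles of any order. We call a subbundle of $\cN_f$ \emph{flat} if this connection preserves it (see \S\ref{sec:foliations}). Our main result is the following.

\begin{theorem}[see Section \ref{sec:flat}]\label{thm:main}
For every $\eps>0$ there is a proper closed subset $Z\subset X$ with the following property. If $f\colon C\to X$ is tangent to $\cF$ and is not contained in $Z$, then every flat subbundle $M\subset\cN_f$ satisfies
\[
\deg M\le\eps\deg f .
\]
In particular $\deg\cN_f\le\eps\deg f$.
\end{theorem}

Neither the genus of $C$ nor the number of points of $f^{-1}(D)$ appears. The analogous bound for the flat subbundles of a variation of Hodge structure is the basis of the Arakelov inequalities for Hodge bundles. Here it gives such an inequality with no Hodge structure present.

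\begin{theorem}[see \S\ref{sec:arakelov}]\label{thm:arakelov}
For every $\eps>0$ there is a proper closed subset $Z\subset X$ such that, for every curve $f$ tangent to $\cF$ and not contained in $Z$, every nonzero subbundle $M\subset\cN_f$ satisfies
\[
\frac{\deg M}{\rk M}\le\frac{q-1}{2}\,\chi(f)+\eps\deg f .
\]
\end{theorem}

We apply this to differential equations. An equation of order $q$ on $X$ is given by a vector field on a variety of dimension $q+1$ mapping to $X$ (Definition \ref{def:ode}).

\begin{theorem}[see \S\ref{sec:ode}]\label{thm:ode}
Fix a differential equation of order $q\ge1$ on $X$, and let $\eps>0$. There is a proper closed subset $Z\subset X$ such that every algebraic solution $f$ not contained in $Z$ satisfies
\[
\deg f^*(K_X+D)\le\Bigl(1+\frac{(n-1)(q-1)}{2}\Bigr)\chi(f)+\eps\deg f .
\]
When $n=2$, the same holds for the curves along which
\[
P\Bigl(x,y,\frac{dy}{dx},\dots,\frac{d^qy}{dx^q}\Bigr)=0,
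\]
where $P$ is a fixed nonzero polynomial and $x,y\in\C(X)$ are algebraically independent.
\end{theorem}

The coefficient of $\chi(f)$ depends only on $n$ and $q$, and in particular not on $\eps$. On a surface it is $(q+1)/2$. Thus Conjecture \ref{conj} holds on every surface for the solutions of any equation of order at most three.

\begin{example}\label{ex:sharp}
On surfaces, the coefficient $(q+1)/2$ is attained by Zariski dense sets of curves for $q=1,2,3$.
\begin{enumerate}
\item The fibers of a product of two curves of genus at least two satisfy $\deg f^*K_X=\chi(f)$.
\item The totally geodesic curves on a compact two-dimensional ball quotient lift to leaves of a foliation on $\PP(T_X)$, and satisfy $\deg f^*K_X=\frac32\chi(f)$. For suitable arithmetic quotients there are infinitely many.
\item The modular correspondences in $(\PP^1\setminus\{0,1,\infty\})^2$ satisfy Jacobi's Schwarzian equation, which has order three. They are \'etale over both factors, so $\deg f^*(K_X+D)=2\chi(f)$.
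\end{enumerate}
\end{example}

Since Theorem \ref{thm:main} has no genus term, it can be applied to all the curves in a leaf. It then says that an algebraic leaf of any dimension behaves numerically as if it moved in a covering family.

\begin{theorem}[see \S\ref{sec:leaves}]\label{thm:leaves}
For every $\eps>0$ there is a proper closed subset $Z\supset D$ of $X$ with the following property. Let $\nu\colon V\to X$ be a resolution of the closure of an algebraic leaf of $\cF$ not contained in $Z$, such that $D_V=\nu^{-1}(D)_{\mathrm{red}}$ has simple normal crossings. Then
\[
K_V+D_V-\nu^*(K_X+D)+\eps\,\nu^*A
\]
is pseudo-effective. If $K_X+D$ is big, then $Z$ can be chosen so that $(V,D_V)$ is of log general type and $\operatorname{vol}(K_V+D_V)\ge(1-\eps)\operatorname{vol}(\nu^*(K_X+D))$.
\end{theorem}

We do not prove Conjecture \ref{conj} in full. For $q>3$ our coefficient exceeds $n$, and our theorems say nothing about curves that satisfy no common differential equation. We also prove nothing about entire curves or about points over number fields.

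\subsection{Reducing modulo a power of a prime}

The proof is a Diophantine approximation argument, carried out in characteristic $p$.

\begin{strategy}\label{strategy}
Suppose that $\cN_f$ has degree greater than $\eps\deg f$.
\begin{enumerate}
\item Choose a prime $p$ of good reduction for $f$, and consider the points of $X$ with values in Witt vectors of length $k+1$. Here $k$ is large but does not depend on $f$.
\item Construct a function of the Witt coordinates that is invariant under small motions along the leaves. It takes values, approximately, in a high power of the determinant of the normal sheaf.
\item The curve has local liftings of Frobenius, and any two of them differ by such a motion. So the function has a well-defined leading term along the curve. A degree count shows that it vanishes there to high order.
\item A zero estimate puts the curve on a hypersurface whose degree depends on neither $f$ nor $p$.
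\end{enumerate}
\end{strategy}

An argument with slopes then passes from $\cN_f$ to its flat subbundles. The singularities of $\cF$ are the obstacle in step (2), and we do not resolve them. Instead we construct many functions with no reference to $\cF$, and take the leading coefficient of one of them in the direction of the leaves. Its regularity need only be checked in codimension one.

\begin{example}\label{ex:frobenius}
Reduction modulo $p$ alone cannot suffice. Let $C$ be a curve of genus $g\ge2$ over $\F_p$. The graphs of the iterates of Frobenius are Zariski dense in $C\times C$ and are tangent to the fibers of the second projection. Along the $e$-th graph, the conormal bundle of this foliation has degree $p^e(2g-2)$. So Theorem \ref{thm:main} is false in characteristic $p$.
\end{example}

\subsection{Previous work}

We compare our results and methods with earlier ones.

\begin{enumerate}
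\item The closest result is McQuillan's theorem \cite{McQuillan}, with Brunella's treatment \cite{Brunella}, that the normal bundle of a reduced foliation on a surface has nonnegative degree along a Zariski dense entire leaf. It grew out of Bogomolov's work on algebraic curves \cite{Bogomolov}. Theorem \ref{thm:main} is an analogue for algebraic curves, in all dimensions and ranks. The recent papers \cite{GGL,SMT} prove the Green--Griffiths--Lang conjecture and a sharp second main theorem for surfaces. The first of them studies the transverse dynamics of a foliation by curves on a jet space. We use neither these papers nor \cite{Alpoge,OpenAI}.

\item Sharp inequalities for points of unbounded degree are known for curves over function fields \cite{Yamanoi}, and Miyaoka \cite{Miyaoka} bounds canonical degrees on surfaces with $c_1^2>c_2$. For Arakelov inequalities in Hodge theory, see \cite{JZ}.

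\item The spaces in step (1) are Greenberg transforms \cite{Greenberg}, or Buium's arithmetic jet spaces \cite{Buium}. Their use in Diophantine geometry goes back to Raynaud \cite{Raynaud} and Buium. The count of sections in step (2) adapts the probabilistic method of Green--Griffiths and Demailly \cite{GG,Demailly}, in an algebraic form close to Cadorel's \cite{Cadorel}.

\item The zero estimate combines a Wronskian argument, as in Roth's lemma \cite{Roth}, with the extraction of Frobenius roots, as in \cite{HH}. Proving integrability by comparing slopes is an idea of Miyaoka (see \cite{CP}). The tensor product lemma needed for it follows Ramanan--Ramanathan \cite{RR} and Totaro \cite{Totaro}.
\end{enumerate}

\subsection{Conventions}

Varieties are irreducible. A \emph{log pair} $(X,D)$ is a smooth projective variety over an algebraically closed field of characteristic zero, with a reduced simple normal crossings divisor. We write $\Omega_{X,D}=\Omega^1_X(\log D)$, and $T_{X,D}$ for its dual. A \emph{curve} in $X$ is a non-constant morphism from a smooth connected projective curve. Line bundles are often written additively. The letter $c$ denotes positive constants that may change from line to line.

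\section{Preliminaries}

\subsection{Foliations}\label{sec:foliations}

A \emph{foliation} $\cF$ on a log pair $(X,D)$ is a vector space of rational vector fields, over the function field of $X$, that is closed under brackets. Its \emph{conormal sheaf} $N^*_\cF\subset\Omega_{X,D}$ is the saturated subsheaf of forms vanishing on $\cF$. By the Frobenius criterion, a saturated subsheaf $\cM\subset\Omega_{X,D}$ is the conormal sheaf of a foliation if and only if $d\cM\subset\cM\wedge\Omega^1_X$ at the generic point. For $v\in\cF$, the Lie derivative acts on the generic fiber of $N^*_\cF$ by $\omega\mapsto\iota_vd\omega$. A subsheaf is \emph{invariant} if its generic fiber is stable under these operators.

Let $f\colon C\to X$ be a curve contained neither in $D$ nor in the locus where $N_\cF^*$ fails to be a subbundle. It is \emph{tangent} to $\cF$ if the sections of $N^*_\cF$ pull back to zero on $C$. We then let $\cN_f$ be the saturation of the image of $f^*N^*_\cF$ in $f^*\Omega_{X,D}$. Let $\omega_1,\dots,\omega_q$ be a basis of $N^*_\cF$ at the generic point of $f(C)$, and let a prime denote differentiation with respect to a coordinate on $C$. The \emph{Bott connection} on the generic fiber of $\cN_f$ is
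\begin{equation}\label{eq:bott}
\nabla\Bigl(\sum_l b_l\,\omega_l\Bigr)=\sum_l\bigl(b_l'\,\omega_l+b_l\,\iota_{f'}d\omega_l\bigr).
\end{equation}

\subsection{Witt vectors}\label{sec:witt}

Fix an integer $k\ge0$ and a prime $p>k$. Let $\F$ be an algebraic closure of $\F_p$, and let $W=W(\F)$. For an $\F$-algebra $B$, let $\WW(B)$ be the ring of Witt vectors
\[
b=(b_0,\dots,b_k)=\sum_j\sV^j[b_j]
\]
of length $k+1$. We call $b_j$ the $j$-th \emph{digit} of $b$, and we let $I(B)$ be the ideal defined by $b_0=0$. We use two standard facts.
\begin{itemize}
\item[(W1)] The $j$-th digit of a sum is a polynomial in the digits of the summands. It is homogeneous of weight $p^j$ when $i$-th digits have weight $p^i$.
\item[(W2)] $\sV^i[a]\cdot\sV^j[b]=\sV^{i+j}[a^{p^j}b^{p^i}]$.
\end{itemize}
In particular $I(B)^{k+1}=0$. Since $p>k$, the series $\exp(z)$ and $\log(1+z)$, truncated in degree $k$, have their usual properties on $I(B)$.

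Let $z_1,\dots,z_n$ be Witt vectors whose digits $z_{ij}$ are variables. We order the variables first by $j$ and then by $i$. We order the monomials $z^a$ lexicographically, starting from the largest variable, and we put
\[
|a|_i=\sum_jp^ja_{ij}.
\]
A substitution is \emph{triangular with diagonal $(g_i)$} if it sends each $z_{ij}$ to $g_i^{p^j}z_{ij}$ plus a polynomial in smaller variables. Over a domain, with all $g_i\ne0$, such a substitution preserves the leading monomial $z^a$ of a polynomial and multiplies its leading coefficient by $\prod_ig_i^{|a|_i}$.

\begin{lemma}\label{lem:digits}
Let $z'=\Phi(z_1,\dots,z_n)$, where $\Phi$ is a polynomial over $\WW(B)$, and let $g_l\in B$ be the $0$-th digit of the coefficient of $z_l$ in $\Phi$. Suppose that $\Phi$ is linear, or else set all the $z_{i0}$ equal to zero. Then the $j$-th digit of $z'$ is
\[
\sum_lg_l^{p^j}z_{lj}+(\text{a polynomial in the digits of index less than }j).
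\]
In the second case it has degree at most $jp^j$, when each $z_{ij}$ is given degree $jp^j$.
\end{lemma}

\begin{proof}
Modulo $\sV^{j+1}$, the element $\sV^j[z_{lj}]$ is killed by $I$, and its product with a Witt vector $b$ is $\sV^j[b_0^{p^j}z_{lj}]$. This gives the first assertion. By (W1) and (W2), the Witt vectors whose $j$-th digit has degree at most $jp^j$ for every $j$ form a subring. This gives the second.
\end{proof}

\subsection{Generic curves}\label{sec:generic}

We will argue by contradiction, starting from a set of curves in a complex variety $X$, possibly with extra data, whose union is Zariski dense. Choose an ultrafilter on this set that contains $\{f:f(C)\not\subset Z\}$ for every proper closed $Z\subset X$. The words ``almost all'' and all limits refer to this ultrafilter. Let $\K\subset\LL$ be the ultraproduct of the inclusions $\C\subset\C(C)$. Then $\K$ is algebraically closed, and the curves define an embedding $\C(X)\subset\LL$.

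A projective variety $Y$ over $\K$ has a model over a finitely generated subring $R\subset\K$. The inclusion of $R$ is induced by homomorphisms $R\to\C$, one for almost every $f$, and these give complex varieties $Y_f$. A point of $Y(\LL)$ amounts to morphisms $g\colon C\to Y_f$ for almost all $f$. If it lies over the generic point of $Y$, then:
\begin{itemize}
\item[(G)] for each line bundle $H$ on $Y$, and for almost all $f$, no nonzero section of $H_f$ vanishes on $g(C)$.
\end{itemize}
Indeed, the ultraproduct of such sections would be a nonzero section of $H$ vanishing at the generic point.

\section{A zero estimate on Witt vectors}

Consider polynomials in the digits $x_{ij}$, $0\le j\le k$, of $n$ Witt vectors. Give $x_{ij}$ the \emph{weight} $p^j$, and let $\wt P$ be the largest weight of a monomial of $P$. Let $F$ be a field containing $\F$, and let $\xi\in\WW(F)^n$. The \emph{index} $\ind_\xi P$ is the least weight of a monomial of $P(\xi+y)$, where the sum is taken in Witt vectors. The index is a valuation.

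For example, the digit $x_{11}$ has weight $p$. Its index at any point with $\xi_{10}\ne0$ is at most $1$, because of the carry in Witt addition. The next proposition is a general form of this observation.

\begin{proposition}\label{prop:zero}
Given $n$, $k$ and $\eta>0$, there is an integer $b$ such that the following holds for every prime $p>b$. Let $P\in\F[x_{ij}]$ be nonzero, and suppose that $\wt P\le w$ and $\ind_\xi P\ge\eta w$ for some $w>0$. Then $(\xi_{10},\dots,\xi_{n0})$ is a zero of a nonzero polynomial over $\F$ of degree at most $b$.
\end{proposition}

\begin{proof}
\emph{Step 1: lowering the weight.} Put $\Lambda=\lceil(4n+4)/\eta\rceil$. After replacing $(P,w)$ by some $(P^e,ew)$, there is a power $Q$ of $p$ with
\[
\tfrac12\Lambda p^kQ\le w\le\Lambda p^kQ .
\]
Thus $\ind_\xi P\ge(2n+2)p^kQ$. As $\F$ is perfect, we can write $P=\sum_\alpha x^\alpha P_\alpha^Q$, where $0\le\alpha_{ij}<Q$ and $P_\alpha\in\F[x_{ij}]$. Each $P_\alpha$ has weight at most $\Lambda p^k$.

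Let $y=x-\xi$. Then $F[x_{ij}]=F[y_{ij}]$ and $F[x_{ij}^Q]=F[y_{ij}^Q]$. Write $P=\sum_\gamma y^\gamma R_\gamma$, with $0\le\gamma_{ij}<Q$ and $R_\gamma\in F[y_{ij}^Q]$. Each $y^\gamma$ has weight at most $2np^kQ$, so $\ind_\xi R_\gamma\ge2p^kQ$. Taking the coefficient of $x^\alpha$ is an $F[y_{ij}^Q]$-linear operation, so $P_\alpha^Q$ lies in the ideal generated by the $R_\gamma$. Replacing $P$ by a nonzero $P_\alpha$, we may therefore assume that
\[
\wt P\le\Lambda p^k,\qquad\ind_\xi P\ge2p^k .
\]
This settles the case $k=0$.

\emph{Step 2: eliminating the last digits.} Let $k\ge1$, and consider the vector fields
\[
\partial_i=\frac{\partial}{\partial x_{i,k-1}}-x_{i,k-1}^{p-1}\frac{\partial}{\partial x_{ik}} .
\]
The field $\partial_i$ is the derivative at $t=0$ of the translation of $x_i$ by $\sV^{k-1}[t]$. It is therefore translation invariant, and has the same expression in the coordinates $y_{ij}$. So it does not raise the weight, and it lowers the index by at most $p^{k-1}$. Evaluating the derivation $\partial_i^p$ on the coordinates and using $(p-1)!=-1$, we find
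\[
\partial_i^p=\partial/\partial x_{ik}.
\]

Let $S=\F[x_{ij}:j<k]$, and let $E$ be the span of all the $\partial^\alpha P$ over the fraction field of $S$. The elements of $E$ have degree at most $\Lambda$ in the last digits, so $r=\dim E$ is at most $r_0=\binom{\Lambda+n}{n}$. The spans of the derivatives of order at most $0,1,2,\dots$ increase strictly until they stabilize. Hence $E$ has a basis $P_1,\dots,P_r$ of derivatives of order less than $r$.

The space $E$ is stable under $\partial_i$, and hence under $\partial/\partial x_{ik}$. If $p>\Lambda$, it follows that $1\in E$. Regard the $P_l$ as polynomials in the last digits, and let $\Delta\in S$ be a nonzero $r\times r$ minor of their matrix of coefficients. By Cramer's rule, $\Delta$ is an $S$-linear combination of the $P_l$. For $p\ge r_0$ we obtain
\[
\wt\Delta\le r_0\Lambda p^k,\qquad\ind_\xi\Delta\ge2p^k-r_0p^{k-1}\ge p^k .
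\]
Since $\Delta$ does not involve the last digits, we conclude by induction on $k$, with $1/(r_0\Lambda)$ in place of $\eta$.
\end{proof}

\section{Arithmetic jets transverse to a foliation}

Throughout this section and the next, we work in the following situation.

\begin{setup}\label{setup}
Let $(X,D)$ be a log pair of dimension $n$ over an algebraically closed field $\K$ of characteristic zero. Let $A$ be very ample, and let $\cF$ be a foliation of codimension $q$. We make the following choices.
\begin{enumerate}
\item A finite morphism $\pi=[a_0:\dots:a_n]\colon X\to\PP^n$, with $a_i\in H^0(X,A)$. Put $x_i=a_i/a_0$. After renumbering, $\cF$ has a basis $v_{q+1},\dots,v_n$ with $v_i(x_l)=\delta_{il}$ for $i,l>q$. These vector fields commute. Put
\[
\omega_l=dx_l-\sum_{i>q}v_i(x_l)\,dx_i\quad(l\le q),\qquad\omega_i=dx_i\quad(i>q).
\]
\item A birational morphism $\beta\colon X'\to X$, with $X'$ smooth and projective, such that the flag $\langle\omega_1,\dots,\omega_i\rangle$ extends to a flag of subbundles of $\beta^*\Omega_{X,D}$. Let $H_1,\dots,H_n$ be its successive quotients. Choose an effective exceptional $\mathbb{Q}$-divisor $E$ such that $A'=\beta^*A-E$ is ample.
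\item An open set $X^\circ\subset X$, with complement of codimension at least two, on which the spaces $\langle v_i,\dots,v_n\rangle$ extend to subbundles $\cF_i\subset T_{X,D}$. For $i>q$, let $G_i$ be the line bundle on $X$ extending $(\cF_i/\cF_{i+1})^\vee$. Then
\begin{equation}\label{eq:det}
\det N^*_\cF=K_X+D-\sum_{i>q}G_i .
\end{equation}
\item A finite cover of $X$ by \emph{charts}. A chart is an affine open set with \'etale coordinates $t_1,\dots,t_n$ in which $D=\{t_1\cdots t_e=0\}$.
\item A nonzero section $h$ of a multiple of $A$, divisible by $a_0$, such that $U=\{h\ne0\}$ is contained in $X^\circ\setminus D$ and in every chart. We also require that $\pi$ is \'etale on $U$, that $\beta$ is an isomorphism over $U$, and that the $v_i$ are regular on $U$.
\end{enumerate}
We spread these data out over a finitely generated subring $R\subset\K$, so that all the stated properties hold on every geometric fiber.

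Now fix $k\ge1$, a prime $p>\max(k,n)$, and a homomorphism $R\to W$. We base change to $W$, and a bar denotes the special fiber. Constants $c$ do not depend on $k$, on $p$, or on the homomorphism. Constants $c_k$ may depend on $k$.
\end{setup}

\subsection{The algebra of jets}

Let $B$ be an $\F$-algebra, and let $\xi\colon\cO(U)\to\WW(B)$ be a point of $U(\WW(B))$, with reduction $\bar\xi\in U(B)$. Given a chart $U'$, put
\begin{equation}\label{eq:coords}
z_i=\log\frac{\xi(t_i)}{[\bar\xi(t_i)]}\quad(i\le e),\qquad z_i=\xi(t_i)-[\bar\xi(t_i)]\quad(i>e).
\end{equation}
Since the coordinates are \'etale, $\xi\mapsto(\bar\xi,z)$ is a bijection onto $U(B)\times I(B)^n$. So the functor $B\mapsto U(\WW(B))$ is represented by
\[
J=\Spec\cO(\bar U)[z_{ij}:1\le i\le n,\ 1\le j\le k].
\]

Let $\partial_i$ be $t_i\,\partial/\partial t_i$ for $i\le e$ and $\partial/\partial t_i$ for $i>e$. Let $\xi_0\colon\cO(U')\to\WW(\cO(\bar U'))$ be the lift of the reduction map with $\xi_0(t_i)=[\bar t_i]$. By Taylor's formula, the universal point is
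\begin{equation}\label{eq:taylor}
\xi(g)=\sum_{|\alpha|\le k}\frac{z^\alpha}{\alpha!}\,\xi_0(\partial^\alpha g).
\end{equation}
Locally, an equation for a component of $D$ is a unit times a monomial in $t_1,\dots,t_e$. Hence, locally on the intersection of two charts, the coordinates \eqref{eq:coords} of the second chart are polynomials in those of the first, with coefficients in $\WW(\cO_{\bar X})$. Their linear coefficients reduce to the transition matrix of $\Omega_{X,D}$.

By Lemma \ref{lem:digits}, the algebras $\cO_{\bar U'}[z_{ij}]$ glue to a sheaf of algebras $\cJ$ on $\bar X$. Give $z_{ij}$ the \emph{degree} $jp^j$. By the same lemma, the polynomials of degree at most $m$ form a locally free subsheaf $\cJ_m\subset\cJ$.

Locally on $\bar X'$, let $(g_{il})$ express a frame adapted to the flag in terms of the frame of a chart. In the variables $\sum_lg_{il}^{p^j}z_{lj}$, all the transition maps are triangular. Therefore:
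\begin{itemize}
\item[(F)] the filtration of $\beta^*\cJ_m$ by leading monomials has successive quotients $\sum_i|a|_iH_i$, one for each monomial $z^a$ of degree at most $m$.
\end{itemize}

\subsection{Moving along the leaves}

The group $I(B)^{n-q}$ acts on $U(\WW(B))$, without changing $\bar\xi$, by
\[
\xi*\tau=\sum_{|\alpha|\le k}\frac{\tau^\alpha}{\alpha!}\,\xi\circ v^\alpha,\qquad\tau=(\tau_{q+1},\dots,\tau_n).
\]

\begin{definition}
Let $L$ be a line bundle on $\bar X$. A section $s$ of $\cJ\otimes L$ is \emph{transverse} if $s(\xi*\tau)=s(\xi)$ for all $B$, $\xi$ and $\tau$.
\end{definition}

\begin{lemma}\label{lem:leaf}
Let $\gamma\colon\cO(U)\to\WW(B)[T]$ be a homomorphism of $W$-algebras such that the coefficient of $T^j$ always lies in $I(B)^j$. Suppose that $\gamma(g)'=\sum_{i>q}\gamma(v_ig)\,\gamma(x_i)'$ for all $g$, where the prime denotes $d/dT$. Then $\gamma|_{T=1}=\gamma|_{T=0}*\tau$, where $\tau_i=\gamma(x_i)|_{T=1}-\gamma(x_i)|_{T=0}$.
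\end{lemma}

\begin{proof}
Put $\tau_i(T)=\gamma(x_i)-\gamma(x_i)|_{T=0}$. The polynomial $\sum_{|\alpha|\le k}(-\tau(T))^\alpha\gamma(v^\alpha g)/\alpha!$ has degree at most $k<p$ in $T$, and its derivative telescopes to zero. So it is constant, which gives $\gamma|_{T=1}*(-\tau)=\gamma|_{T=0}$.
\end{proof}

We next choose coordinates on $J$ adapted to this action. Use the coordinates \eqref{eq:coords} attached to $(U;x_1,\dots,x_n)$, with $e=0$, and put
\[
\tau_i=z_i\quad(i>q),\qquad\sigma_l=z_l(\xi*(-\tau))\quad(l\le q).
\]
These are polynomials in $z$ whose linear parts reduce to $\omega_1,\dots,\omega_n$. By Lemma \ref{lem:digits}, their digits are coordinates on $J$ that define the same degree and the same leading monomials as the variables in (F). The action fixes $\sigma$ and translates $\tau$.

\begin{lemma}\label{lem:leading}
Let $s\in H^0(\bar X,\cJ_m\otimes L)$ be nonzero. Write $s=\sum_as_a(\sigma)\,\tau^a$ over $\bar U$, and let $\tau^a$ be the largest monomial that occurs. Then $s_a$ extends to a transverse global section of
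\[
\cJ_m\otimes\Bigl(L+\sum_{i>q}|a|_iG_i\Bigr),
\]
where $G_i$ is trivialized over $U$ by $\omega_i$.
\end{lemma}

\begin{proof}
The function $s_a$ is transverse and has degree at most $m$. As $\bar X$ is smooth and $\cJ_m$ is locally free, it suffices to check that it is regular on $\bar X^\circ$.

Work near a point of $\bar X^\circ$, inside a chart. Choose logarithmic vector fields
\[
u_i=g_iv_i+\sum_{l>i}g_{il}v_l\qquad(i>q)
\]
that form a frame adapted to the $\cF_i$. Let $\theta_{q+1},\dots,\theta_n$ be Witt vectors with $\theta_{i0}=0$, whose other digits are new variables, and put $u=\sum_i\theta_iu_i$. Consider the point $\xi^\theta=\xi\circ\exp(u)$, where $\xi$ is the universal point.

Since $u$ is logarithmic, the chart coordinates of $\xi^\theta$ have the form $z_l+\xi(r_l)$, where $r_l$ is a polynomial in $\theta$ with regular coefficients. By \eqref{eq:taylor}, the coefficients of $s(\xi^\theta)$, as a polynomial in the $\theta_{ij}$, are regular sections of $\cJ\otimes L$.

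On the other hand, Lemma \ref{lem:leaf}, applied to $\xi\circ\exp(Tu)$ on the part of $U$ under consideration, shows that $\xi^\theta$ has the same $\sigma$ as $\xi$. Its $\tau$-coordinates are
\[
\tau_i+\xi(\exp(u)x_i-x_i)=\tau_i+\xi(g_i)\theta_i+\sum_{l<i}\xi(g_{li})\theta_l+(\text{terms of higher order in }\theta).
\]
By Lemma \ref{lem:digits}, their digits are triangular in the $\theta_{ij}$, with diagonal $(\bar g_i)$. So the coefficient of $\theta^a$ in $s(\xi^\theta)$ is $s_a\prod_i\bar g_i^{|a|_i}$. This is therefore regular. Since $g_i=\omega_i(u_i)$, that is what we had to prove.
\end{proof}

\subsection{The auxiliary function}

\begin{proposition}\label{prop:aux}
Let $\eps\in(0,1)$ be rational. There are $k\ge1$ and $\kappa>0$ such that the following holds for every $p>\max(k,n)$ and every $R\to W$. There are positive integers $m$, $\lambda=\kappa m$ and $\lambda_{q+1},\dots,\lambda_n$, with $|\lambda_i-\lambda|\le\eps\lambda$, and a nonzero transverse global section of $\cJ_m\otimes L$, where
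\begin{equation}\label{eq:L}
L=\lambda(\eps A-K_X-D)+\sum_{i>q}\lambda_iG_i .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: cohomology bounds.} The variety $\bar X'$ lifts to $W$ and $p>n$, so Kodaira vanishing holds on it \cite[Corollaire 2.8]{DI}. Let $H$ be an integral combination of $\beta^*A$, the $H_i$, the $\beta^*G_i$ and the components of $E$, with coefficients of absolute value at most $t$, where $t\ge1$. We claim that
\begin{equation}\label{eq:hbound}
h^0(\bar X',H)\le ct^n,\qquad h^1(\bar X',H)\le ct^n .
\end{equation}
Choose a very ample multiple $A''=t'A'$, with $t'\le ct$, such that $H+A''-K_{X'}$ is ample. The Koszul complex of $n+1$ sections of $A''$ with no common zero is a right resolution of $H$ by sums of the bundles $H+jA''$, for $1\le j\le n+1$. These bundles have no higher cohomology, and their Euler characteristics are at most $ct^n$. This proves the claim.

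\emph{Step 2: most monomials are balanced.} Put
\[
\ell_k=\sum_{j=1}^k\frac1j,\qquad\kappa=\frac{\ell_k}{nk+1},\qquad\lambda=\kappa m,
\]
where $m$ is divisible enough that $\lambda$, $\eps\lambda$ and $\eps\lambda E$ are integral. Fix $0<\delta\le\eps$ such that $\frac\eps2A'+\sum\delta_iH_i$ is ample on every fiber whenever all $|\delta_i|\le\delta$. Call a monomial $z^a$ \emph{balanced} if $\bigl||a|_i-\lambda\bigr|\le\delta\lambda$ for all $i$. Let $N_m$ be the number of monomials of degree at most $m$. We claim that the limit
\begin{equation}\label{eq:lln}
e_k=\lim_{m\to\infty}\frac1{N_m}\sum_{a\text{ unbalanced}}\Bigl(1+\sum_i\frac{|a|_i}{\lambda}\Bigr)^n
\end{equation}
does not depend on $p$, and tends to $0$ as $k\to\infty$.

As $m\to\infty$, the points $(jp^ja_{ij}/m)$ equidistribute in the standard simplex of dimension $nk$. This gives the independence of $p$. A uniform point of this simplex has the law of $(T_{ij}/T)$. Here the $T_{ij}$ and one further variable are independent exponential variables of mean one, and their sum $T$ is independent of $(T_{ij}/T)$. The limit law of $|a|_i/m$ is that of $S_i/T$, where $S_i=\sum_jT_{ij}/j$. The variable $S_i$ has mean $\ell_k$, which tends to infinity, and its higher cumulants are bounded in $k$. So for each fixed $r$,
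\[
\mathbb{E}\bigl[(S_i/T)^r\bigr]=\frac{\mathbb{E}[S_i^r]}{\mathbb{E}[T^r]}\sim\kappa^r\qquad(k\to\infty).
\]
Hence $S_i/(\kappa T)\to1$ in every $L^r$, which proves the claim.

\emph{Step 3: there are many sections.} Let $L_0=\lambda(\eps A-K_X-D)$. By (F), the sheaf $\beta^*(\cJ_m\otimes L_0)(-\eps\lambda E)$ has a filtration with quotients
\[
H_a=\eps\lambda A'+\sum_i(|a|_i-\lambda)H_i .
\]
Its sections inject into $H^0(\bar X,\cJ_m\otimes L_0)$. If $a$ is balanced and $m$ is large, Kodaira vanishing and Riemann--Roch give $h^1(H_a)=0$ and $h^0(H_a)\ge c_0\lambda^n$, where $c_0>0$ is independent of $k$ and $p$. The function $h^0-h^1$ is superadditive in short exact sequences. By \eqref{eq:hbound} and \eqref{eq:lln},
\begin{equation}\label{eq:lower}
\liminf_{m\to\infty}\frac{h^0(\bar X,\cJ_m\otimes L_0)}{N_m\lambda^n}\ge c_0-ce_k .
\end{equation}

\emph{Step 4: some leading monomial is balanced.} Filter $H^0(\bar X,\cJ_m\otimes L_0)$ by leading monomials $\tau^a\sigma^{a'}$, now comparing the $\tau$-parts first. By Lemma \ref{lem:leading} followed by (F), the quotient indexed by $\tau^a\sigma^{a'}$ embeds in the space of sections on $\bar X'$ of
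\[
\beta^*\Bigl(L_0+\sum_{i>q}|a|_iG_i\Bigr)+\sum_{l\le q}|a'|_lH_l .
\]
By \eqref{eq:hbound} and \eqref{eq:lln}, the unbalanced monomials account for dimension at most $(ce_k+o(1))N_m\lambda^n$. Choose $k$, independently of $p$, so large that $2ce_k<c_0$, and then take $m$ large. By \eqref{eq:lower}, some section $s$ has a balanced leading monomial $\tau^a\sigma^{a'}$. By Lemma \ref{lem:leading}, its coefficient $s_a$ is the required section, with $\lambda_i=|a|_i$.
\end{proof}

To apply the zero estimate we need a polynomial. We regard the digits $x_{ij}$ of $\xi(x_i)$ as functions on $J$. For $j\ge1$ they are the coordinates $z_{ij}$ attached to $(U;x_1,\dots,x_n)$.

\begin{lemma}\label{lem:norm}
Let $s$ be the section given by Proposition \ref{prop:aux}. There is a nonzero polynomial $P\in\F[x_{ij}]$ with $\wt P\le c_km$ that is divisible by $s$ on $J$.
\end{lemma}

\begin{proof}
Say that a Witt vector over $\cO(J)=\cO(\bar U)[x_{ij}:j\ge1]$ has \emph{size} at most $t$ if, for each $j$, the coefficients of its $j$-th digit become regular on $\bar X$ after multiplication by $h^{tp^j}$. By (W1) and (W2), sums preserve a bound on the size, and the bounds add under products.

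Write $\cO(U)=R[x,g]/(\Phi)$ over $R$, where $g$ and $\Phi$ are finite tuples. Since $U$ is \'etale over $\Spec R[x]$, there is a polynomial matrix $\Psi$ with $\Psi\cdot\partial\Phi/\partial g\equiv1$ modulo $\Phi$. Start from $\gamma=[\bar g]$ and iterate
\[
\gamma\mapsto\gamma-\Psi(\xi(x),\gamma)\,\Phi(\xi(x),\gamma).
\]
As $I^{k+1}=0$, this reaches $\xi(g)$ in at most $k$ steps. Thus $\xi(g)$ is a polynomial in $\xi(x)$ and $[\bar g]$, and this polynomial does not depend on $p$. It follows that the coordinates \eqref{eq:coords} of every chart have size at most $c_k$.

Expanding $s$ in each chart, we see that the coefficients of $h^{c_km}s$, as a polynomial in the $x_{ij}$ with $j\ge1$, are regular on all of $\bar X$. Multiply also by a nonzero section of $tA-L$ with $t\le c_km$, and divide by the appropriate power of $a_0$. We obtain a nonzero multiple $\tilde s$ of $s$ whose coefficients lie in $a_0^{-t'}H^0(\bar X,t'A)$, with $t'\le c_km$. Its weight in the $x_{ij}$ with $j\ge1$ is at most $m$. Let $P$ be the norm of $\tilde s$ along the finite flat morphism $\pi^{-1}(\mathbb{A}^n)\to\mathbb{A}^n$. It is nonzero, is divisible by $\tilde s$, and has weight at most $(t'+m)\deg\pi$.
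\end{proof}

\section{Tangent curves of positive conormal degree}

\begin{proposition}\label{prop:bounded}
In Setup \ref{setup}, let $\eps>0$. There is an integer $b$ such that the following holds for the complex fiber of $X$ at any homomorphism $R\to\C$. Every curve $f$ tangent to $\cF$ with
\[
\deg f^*\det N^*_\cF>\eps\deg f
\]
is contained in a member of $|bA|$.
\end{proposition}

\begin{proof}
We may assume that $f(C)$ meets $U$. Then $f$ lifts to $X'$, and the degrees of the $G_i$ and the $H_i$ on $C$ are at most $c\deg f$ in absolute value. Apply Proposition \ref{prop:aux} with a sufficiently small number in place of $\eps$. This fixes $k$ and $\kappa$ independently of $f$. By \eqref{eq:det} and \eqref{eq:L}, it also ensures that
\begin{equation}\label{eq:negative}
\deg f^*L\le-\tfrac12\eps\lambda\deg f .
\end{equation}

Spread $f$ out over a finitely generated subring $R'\subset\C$ that contains the image of $R$ and is smooth over $\mathbb{Z}$. We may assume that $C$ is smooth over $R'$, that $f^*D$ is supported on disjoint sections, and that $f^{-1}(U)$ meets every fiber. For all large $p$ there is a homomorphism $R'\to W$. We base change along it, and we let $s$ be the transverse section of $\cJ_m\otimes L$ given by Proposition \ref{prop:aux}. Put $F=\F(\bar C)$.

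\emph{Step 1: local expansions.} Cover $\bar C$ by small affine open sets $C'\subset C$, each mapping into a chart. Choose on $C'$ an \'etale coordinate $t$ such that $f^*t_1,\dots,f^*t_e$ are units times powers of $t$. Let $\phi\colon\cO(C')\to\WW(\cO(\bar C'))$ be the lift of the reduction map with $\phi(t)=[\bar t]$, and put $\xi=\phi\circ f^*$. By the choice of $t$, the coordinates \eqref{eq:coords} of $\xi$ lie in $I(\cO(\bar C'))$.

Let $y_1,\dots,y_n$ be Witt vectors with variable digits $y_{ij}$, $0\le j\le k$, and let $B=\cO(\bar C')[y_{ij}][[\varpi]]$. There is a unique $\WW(B)$-point $\xi_y$ of the chart that specializes to $\xi$ at $\varpi=0$ and satisfies
\[
\xi_y(t_i)=\xi(t_i)(1+[\varpi]y_i)\quad(i\le e),\qquad\xi_y(t_i)=\xi(t_i)+[\varpi]y_i\quad(i>e).
\]
Its coordinates \eqref{eq:coords} lie in $I(B)$, so $s(\xi_y)\in B$ once $L$ is trivialized. This element is nonzero, as it is the Taylor expansion of a nonzero function at an $F$-point of the smooth irreducible scheme $J$. The digits of $[\varpi]y_i$ are $\varpi^{p^j}y_{ij}$, so
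\[
s(\xi_y)=\varpi^wP_\xi(y)+O(\varpi^{w+1}),
\]
where $P_\xi\in\cO(\bar C')[y_{ij}]$ is nonzero and homogeneous of weight $w$.

\emph{Step 2: comparing two expansions.} Let $\phi,\xi$ and $\phi',\xi'$ come from two such choices, and work over $F$. By Taylor's formula, $\phi'=\phi\circ\exp(\theta\,d/dt)$, where $\theta=\phi'(t)-\phi(t)\in I(F)$. Since $f$ is tangent to $\cF$ over $W$, Lemma \ref{lem:leaf} applies to $\phi\circ\exp(T\theta\,d/dt)\circ f^*$. It gives $\xi'=\xi*\tau$ for some $\tau\in I(F)^{n-q}$. Expanding to first order in $[\varpi]$, we find
\[
\xi_y*\tau=\xi'_{y'},\qquad y'\equiv gy\pmod{[\varpi]}.
\]
Here $g\in\mathrm{GL}_n(\WW(F))$ reduces to the transition matrix between the two charts. As $s$ is transverse, $s(\xi_y)=s(\xi'_{y'})$. Hence $w$ is the same for $\xi$ and $\xi'$, and
\[
P_\xi(y)=P_{\xi'}(gy)
\]
as polynomials with values in $f^*L$.

On each $C'$, change $y$ by a matrix in $\mathrm{GL}_n(\WW(\cO(\bar C')))$ whose reduction passes to a frame adapted to the flag of Setup \ref{setup}(2). By Lemma \ref{lem:digits}, the substitutions $y\mapsto gy$ then become triangular. So all the $P_\xi$ have the same leading monomial $y^a$. Their leading coefficients glue to a nonzero section on $\bar C$ of the pullback of
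\[
\beta^*L+\sum_i|a|_iH_i,\qquad\text{where }\sum_i|a|_i=w .
\]
This line bundle must have nonnegative degree. By \eqref{eq:negative},
\[
w\ge\frac{\eps\lambda}{2c}=\frac{\eps\kappa}{2c}\,m .
\]

\emph{Step 3: conclusion.} Over $F$, we may also compute $w$ in the coordinates $x_1,\dots,x_n$. So the polynomial $P$ of Lemma \ref{lem:norm} has index at least $w$ at $(\xi(x_1),\dots,\xi(x_n))$, and it has weight at most $c_km$. The ratio of these numbers is bounded below independently of $f$ and $p$. Proposition \ref{prop:zero} therefore gives an integer $b$, independent of $f$ and $p$, with the following property: for $p$ large, the monomials of degree at most $b$ in $f^*x_1,\dots,f^*x_n$ are linearly dependent on $\bar C$.

If these monomials were linearly independent over $\C$, we could have localized $R'$ so that they remained independent on every fiber. So they are dependent over $\C$, and $f(C)$ lies in a member of $|bA|$.
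\end{proof}

\section{Flat subbundles}\label{sec:flat}

We now prove Theorem \ref{thm:main}. A flat subbundle need not come from a foliation, and the following lemma will let us replace it by one that does.

Let $Y$ be a smooth projective variety over an algebraically closed field of characteristic zero. Let $\deg\colon\operatorname{Pic}(Y)\to\mathbb{R}$ be a homomorphism that is nonnegative on effective divisors, and define the degree and the slope of a torsion-free sheaf using its determinant. Let $\cG$ be a foliation on $Y$.

\begin{lemma}\label{lem:tensor}
Let $\cE_1,\cE_2,\cE_3$ be torsion-free sheaves whose generic fibers carry connections along $\cG$. Suppose that every nonzero invariant subsheaf of $\cE_i$ has slope at most $\mu_i$. If $\cE_1\otimes\cE_2\otimes\cE_3$ has a nonzero horizontal rational section $T$ that is regular in codimension one, then $\mu_1+\mu_2+\mu_3\ge0$.
\end{lemma}

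\begin{proof}
Let $K$ be the function field of $Y$, and let $E_i$ be the generic fiber of $\cE_i$. The tensor $T$ is unstable for $\prod_i\mathrm{GL}(E_i)$, because this group contains the scalars. We use two results of invariant theory.
\begin{enumerate}
\item The optimal destabilizing one-parameter subgroups of $T$ define canonical decreasing weight filtrations $F^wE_i$. They are defined over $K$ and commute with extension of the field \cite{Kempf}.
\item Let $T_0\ne0$ be the leading term of $T$ for the induced filtration of the tensor product. There is a homogeneous polynomial $\Phi$, of some degree $r>0$, on the graded piece containing $T_0$, such that $\Phi(T_0)\ne0$. Under $\prod_{i,w}\mathrm{GL}(\gr^wE_i)$ it transforms by the character $\prod_{i,w}\det(\gr^wE_i)^{aw}$, for some rational $a>0$ \cite[Proposition 1.12]{RR}.
\end{enumerate}
The character in (2) is polynomial, so all the weights $w$ are nonnegative. Restricting it to the scalars in $\mathrm{GL}(E_i)$ gives $a\sum_ww\dim\gr^wE_i=r$ for each $i$.

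The filtrations are invariant. Indeed, for $v\in\cG$, the map $\exp(t\nabla_v)$ identifies the extensions of $E_i$ along the two embeddings $\mathrm{id}$ and $\exp(tv)$ of $K$ in $K(\!(t)\!)$. It preserves $T$, so it preserves the filtrations by (1).

Saturate the filtrations in the $\cE_i$. Then $\Phi(T_0)$ is a nonzero section of $\sum_{i,w}aw\det(\gr^w\cE_i)$ that is regular in codimension one. Hence
\[
0\le a\sum_i\int_0^\infty\deg F^w\cE_i\,dw\le a\sum_i\mu_i\int_0^\infty\rk F^w\cE_i\,dw=r(\mu_1+\mu_2+\mu_3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $\eps$. Apply \S\ref{sec:generic} to the set of pairs $(f,M)$ with $M\subset\cN_f$ flat and $\deg M>\eps\deg f$.

\emph{Step 1: a variety on which the curves are generic.} Almost all the $M$ have the same rank. They define an $\LL$-point of a Grassmann bundle $\mathrm{Gr}$ of $\Omega_{X,D}$. Let $Y$ be a resolution of the closure of this point in $\mathrm{Gr}_\K$, chosen so that the reduced preimage $D_Y$ of $D$ has simple normal crossings. Let $\rho\colon Y\to X$ be the projection, and let $\cM\subset\rho^*\Omega_{X,D}$ be the tautological subbundle. We obtain curves $g\colon C\to Y_f$ that satisfy (G). For a line bundle $H$ on $Y$, put
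\[
\deg H=\lim\frac{\deg g^*H_f}{\deg f}.
\]
By (G), this is nonnegative on effective divisors. It is also finite. Indeed, $H_0=c\rho^*A-\det\cM$ is big for large $c$ and has $\deg H_0\le c$, and for every $H$ the divisors $tH_0\pm H$ are effective for some $t$. By construction, $\deg\cM\ge\eps$.

Let $\cM_0$ and $\cM_1$ be the kernel and the image of $\cM\to\Omega_{Y,D_Y}$. Since $\C(X)\subset\K(Y)$, the map $\rho^*\Omega_{X,D}\to\Omega^1_{Y/\C}(\log D_Y)$ is injective. So $\cM_0$ embeds in the kernel of $\Omega^1_{Y/\C}(\log D_Y)\to\Omega_{Y,D_Y}$, which is the free sheaf $\Omega^1_{\K/\C}\otimes\cO_Y$. Thus $\deg\cM_0\le0$, and $\deg\cM_1>0$.

\emph{Step 2: a foliation on $Y$.} Let $\cG$ be the space of rational vector fields $v$ on $Y$ such that
\begin{equation}\label{eq:cauchy}
\iota_v\omega=0\quad\text{and}\quad\iota_vd\omega\in\cM_1\qquad\text{for all }\omega\in\cM_1,
\end{equation}
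at the generic point. These are the Cauchy characteristics of $\cM_1$. Cartan's formulas show that $\cG$ is a foliation, and $\cM_1$ is an invariant subsheaf of $N^*_\cG$.

Almost all the curves $g$ are tangent to $\cG$. To see this, let $\omega=\sum b_l\rho^*\omega_l$ be a rational section of $\cM$, where the $\omega_l$ form a rational basis of $N^*_\cF$. Regard $\omega$ as a form on $Y$. Since $\omega_l(f')=0$, we have $\iota_{g'}\omega=0$, and by \eqref{eq:bott} the form $\iota_{g'}d\omega$ is the image of $\nabla\omega$. As $M$ is flat, $g'$ satisfies the linear conditions \eqref{eq:cauchy}.

\emph{Step 3: an integrable subsheaf of positive degree.} Let $\delta_j$ be the supremum of the degrees of the invariant subsheaves of $N^*_\cG$ of rank at most $j$. These numbers are finite, because $\Omega_{Y,D_Y}$ embeds in a sum of line bundles. Their maximum $\delta$ is positive, while $\delta_0=0$. Let $r$ be minimal with $\delta_r=\delta$, and put $\gamma=\delta-\delta_{r-1}>0$. Choose a saturated invariant subsheaf $\cM_2\subset N^*_\cG$ of rank $r$ with
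\[
\deg\cM_2>\delta-\frac{\gamma}{8r}>0 .
\]
Every nonzero torsion-free invariant quotient of $\cM_2$ has degree at least $\gamma/2$, and hence slope at least $\gamma/2r$. Every nonzero invariant subsheaf of $\mathcal{Q}=N^*_\cG/\cM_2$ has slope at most $\gamma/8r$.

Consider the $\cO_Y$-linear map
\[
T\colon\cM_2\to\Lambda^2(\Omega_{Y,D_Y}/\cM_2),\qquad\omega\mapsto d\omega .
\]
For $v\in\cG$ we have $\iota_vd\omega\in\cM_2$, so in codimension one $T$ takes values in $\Lambda^2\mathcal{Q}$. It is horizontal, because Lie derivatives commute with $d$. Since $-\gamma/2r+2\cdot\gamma/8r<0$, Lemma \ref{lem:tensor}, applied to $\cM_2^\vee$, $\mathcal{Q}$ and $\mathcal{Q}$, shows that $T=0$. Thus $\cM_2$ is the conormal sheaf of a foliation containing $\cG$.

\emph{Step 4: conclusion.} Let $A_Y$ be very ample on $Y$. As $\deg\cM_2>0$ and $\deg A_Y<\infty$, there is $\eps'>0$ such that
\[
\deg g^*\det\cM_2>\eps'\deg g^*A_Y
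\]
for almost all $g$. These curves are tangent to the foliation defined by $\cM_2$. By Proposition \ref{prop:bounded}, almost all of them lie in members of $|bA_Y|$, for a fixed $b$. This contradicts (G).
\end{proof}

\section{Arakelov and Lang--Vojta inequalities}

For a curve $f\colon C\to X$, let $\omega_{C,D}$ be the sheaf of $1$-forms on $C$ with at most simple poles along $f^{-1}(D)$. Its degree is at most $\chi(f)$.

\subsection{The Arakelov inequality}\label{sec:arakelov}

We would like to differentiate a subbundle until it becomes flat. The poles of the Bott connection prevent us from controlling degrees in this process. We absorb them by lifting the curves to iterated projectivized tangent bundles.

\begin{proof}[Proof of Theorem \ref{thm:arakelov}]
For $q=1$ this is Theorem \ref{thm:main}, so let $q\ge2$. Suppose that the theorem fails, and apply \S\ref{sec:generic} to the counterexamples $(f,M)$. We may assume that each $M$ is semistable. Subbundles of $f^*\Omega_{X,D}$ have slope at most $c\deg f$, so the counterexamples satisfy $\chi(f)\le c\deg f$.

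We define complex log pairs $(X_j,D_j)$ and lifts $f_j\colon C\to X_j$, starting from $(X,D)$ and $f$. The tangent directions of the $f_j$ give an $\LL$-point of $\PP(T_{X_j,D_j})$. Let $X_{j+1}$ be a resolution of its closure over $\C$, such that the reduced preimage $D_{j+1}$ of $D_j$ has simple normal crossings. The map $X_{j+1}\to X_j$ is dominant. Almost all the curves lift to $X_{j+1}$, and almost all the lifts avoid any given proper closed subset. The tautological bundle $\cO(1)$ pulls back to a subsheaf of $\omega_{C,D}$. Hence, by induction, almost all the $f_j$ have degree at most $c\deg f$ for a fixed polarization of $X_j$.

Pull $\cF$ back to each $X_j$, and write $\cN_j=\cN_{f_j}$. The bundles $\cN_0\subset\cN_1\subset\cdots$ have the same generic fiber and the same connection. We claim that
\begin{equation}\label{eq:transversal}
\nabla\cN_j\subset\cN_{j+1}\otimes\omega_{C,D}.
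\end{equation}
It is enough to treat $j=0$. Near a point of $C$, choose a frame $\theta_1,\dots,\theta_n$ of $\Omega_{X,D}$ consisting of closed forms. Let a prime denote a local generator of the dual of $\omega_{C,D}$. After renumbering, we have $\theta_i(f')=u\,f_1^*p_i$, where $u$ is regular on $C$, where $p_1=1$, and where the $p_i$ are the standard coordinates on an affine chart of $\PP(T_{X,D})$.

Write $\omega_l=\sum_ic_{li}\theta_i$ for a rational basis of $N^*_\cF$. Since the curves are tangent to $\cF$, we have $\sum_ic_{li}p_i=0$ on $X_1$. Hence, as forms on $X_1$ along $f_1$,
\[
\iota_{f'}d\omega_l=\sum_ic_{li}'\theta_i-u\sum_ip_i\,dc_{li}=\sum_ic_{li}'\theta_i+u\sum_ic_{li}\,dp_i .
\]
So for a local section $\omega=\sum_ia_i\theta_i$ of $\cN_0$, formula \eqref{eq:bott} becomes
\[
\nabla\omega=\sum_ia_i'\theta_i+u\sum_ia_i\,dp_i .
\]
This is a regular section of $f_1^*\Omega_{X_1,D_1}$, which proves \eqref{eq:transversal}.

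Let $M_j\subset\cN_q$ be the subbundle spanned generically by the derivatives of order at most $j$ of the sections of $M$. The $M_j$ increase strictly until they reach a flat subbundle $M_\infty$, of some rank $r\le q$. Let $r_j$ be the rank of $M_j/M_{j-1}$, where $M_{-1}=0$. Then $\sum_jjr_j\le\binom r2$. By \eqref{eq:transversal}, for $j\le q$ the operator $\nabla^j$ induces a generically surjective map of bundles
\[
M\otimes\omega_{C,D}^{-j}\to M_j/M_{j-1}.
\]
Let $\mu$ be the slope of $M$. As $M$ is semistable,
\[
\deg M_\infty\ge\sum_jr_j\bigl(\mu-j\chi(f)\bigr)\ge r\Bigl(\mu-\frac{q-1}{2}\chi(f)\Bigr)>\eps\deg f .
\]
Since $\deg f_q\le c\deg f$, this contradicts Theorem \ref{thm:main} on $(X_q,D_q)$.
\end{proof}

\subsection{Differential equations}\label{sec:ode}

\begin{definition}\label{def:ode}
A \emph{differential equation of order $q$} on $X$ consists of a smooth variety $Y$ of dimension $q+1$, not necessarily complete, a morphism $Y\to X$, and a nowhere vanishing vector field on $Y$. An \emph{algebraic solution} is a curve $f\colon C\to X$ that lifts to a rational map $C\dashrightarrow Y$ tangent to the vector field.
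\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:ode}]
Suppose that the theorem fails, and apply \S\ref{sec:generic} to the counterexamples. They satisfy $\chi(f)\le c\deg f$. Choose $x\in\C(X)$ that is non-constant on almost all of them; in the second assertion, take the given $x$. Then $d/dx$ is a derivation of $\LL$. Let $K\subset\LL$ be the smallest subfield that contains $\C(X)$ and is stable under $d/dx$.

The field $K$ is finitely generated over $\C$, of transcendence degree at most $q+1$. In the first assertion, this holds because $K$ is contained in the residue field of the $\LL$-point of $Y$ given by the lifts, and that field is stable under $d/dx$. In the second, let $j\le q$ be minimal such that $x,y,\dots,d^jy/dx^j$ are algebraically dependent in $\LL$. Differentiating a relation of least degree shows that these elements generate $K$ over $\C(X)$.

Let $(X_1,D_1)$ be a log pair over $X$ with function field $K$, where $D_1$ is the reduced preimage of $D$. The derivation $d/dx$ defines a foliation of rank one and codimension at most $q$ on $X_1$. Almost every $f$ lifts to a tangent curve $f_1\colon C\to X_1$, and almost all the $f_1$ avoid any given proper closed subset. For a function $u$ on $C$ we have
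\[
\deg(du/dx)\le2\deg u+2\deg x+2g(C)-2 .
\]
Applying this to generators of $K$, we get $\deg f_1\le c\deg f$ for almost all $f$.

The kernel $M$ of $f^*\Omega_{X,D}\to\omega_{C,D}$ has rank $n-1$, and it injects into $\cN_{f_1}$. By Theorem \ref{thm:arakelov}, for every $\eps'>0$ and almost all $f$,
\[
\deg f^*(K_X+D)\le\chi(f)+\deg M\le\chi(f)+(n-1)\Bigl(\frac{q-1}{2}\chi(f)+\eps'\deg f_1\Bigr).
\]
For small $\eps'$ this is a contradiction.
\end{proof}

\begin{remark}
By Green and Griffiths \cite{GG}, the rational and elliptic curves on a surface of general type satisfy a common algebraic differential equation. So Theorem \ref{thm:ode} implies that there are only finitely many of them. This finiteness is also a consequence of \cite{OpenAI}; see \cite{GGL}.
\end{remark}

\subsection{Algebraic leaves}\label{sec:leaves}

\begin{proof}[Proof of Theorem \ref{thm:leaves}]
Take $Z$ as in Theorem \ref{thm:main}, enlarged to contain $D$ and the singular locus of $\cF$. A divisor on $V$ is pseudo-effective if it has nonnegative degree on the general member of every covering family of curves \cite{BDPP}. Let $C$ be the normalization of such a member, and let $f\colon C\to X$ be the induced curve. It is tangent to $\cF$ and is not contained in $Z$. The map
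\[
f^*\Omega_{X,D}\to\Omega_{V,D_V}|_C
\]
is generically surjective, and its kernel is $\cN_f$. Therefore
\[
\deg f^*(K_X+D)\le(K_V+D_V)\cdot C+\deg\cN_f\le(K_V+D_V)\cdot C+\eps\deg f ,
\]
which proves the first assertion.

Now suppose that $K_X+D$ is big. Write it as the sum of a positive multiple of $A$ and an effective $\mathbb{Q}$-divisor, and add the support of the latter to $Z$. Then $\nu^*(K_X+D)$ is big. For any $\eps'>0$, the first assertion lets us choose $Z$ so that $K_V+D_V-(1-\eps')\nu^*(K_X+D)$ is pseudo-effective. Adding a pseudo-effective class does not decrease the volume, and the result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alpoge} L. Alp\"oge, announcement of a proof of Vojta's conjecture, December 7, 2026.

\bibitem{Arakelov} S. Ju. Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 1269--1293.

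\bibitem{ACG} P. Autissier, A. Chambert-Loir and C. Gasbarri, \emph{On the canonical degrees of curves in varieties of general type}, Geom. Funct. Anal. 22 (2012), 1051--1061.

\bibitem{Bogomolov} F. A. Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR 236 (1977), 1041--1044.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{Brunella} M. Brunella, \emph{Courbes enti\`eres et feuilletages holomorphes}, Enseign. Math. 45 (1999), 195--216.

\bibitem{Buium} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. 82 (1996), 349--367.

\bibitem{Cadorel} B. Cadorel, \emph{Generalized algebraic Morse inequalities and jet differentials}, preprint, 2019.

\bibitem{CP} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019), 1--49.

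\bibitem{CGMP} R. C. Chen, N. Garcia-Fritz, S. Mathur and H. Pasten, \emph{Towards Lang--Vojta via degeneration}, arXiv:2602.06956.

\bibitem{CR} C. Ciliberto and X. Roulleau, \emph{On finiteness of curves with high canonical degree on a surface}, arXiv:1406.7478.

\bibitem{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987), 247--270.

\bibitem{Demailly} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011), 1165--1207.

\bibitem{GG} M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980, 41--74.

\bibitem{Greenberg} M. J. Greenberg, \emph{Schemata over local rings}, Ann. of Math. 73 (1961), 624--648.

\bibitem{HH} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. 147 (2002), 349--369.

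\bibitem{JZ} J. Jost and K. Zuo, \emph{Arakelov type inequalities for Hodge bundles over algebraic varieties, I}, J. Algebraic Geom. 11 (2002), 535--546.

\bibitem{Kempf} G. R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.

\bibitem{McQuillan} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998), 121--174.

\bibitem{Miyaoka} Y. Miyaoka, \emph{The orbibundle Miyaoka--Yau--Sakai inequality and an effective Bogomolov--McQuillan theorem}, Publ. Res. Inst. Math. Sci. 44 (2008), 403--417.

\bibitem{OpenAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 11, 2026.

\bibitem{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984), 269--291.

\bibitem{Raynaud} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983), 207--233.

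\bibitem{Roth} K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika 2 (1955), 1--20.

\bibitem{Totaro} B. Totaro, \emph{Tensor products in $p$-adic Hodge theory}, Duke Math. J. 83 (1996), 79--104.

\bibitem{Vojta} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. 1239, Springer, 1987.

\bibitem{Yamanoi} K. Yamanoi, \emph{The second main theorem for small functions and related problems}, Acta Math. 192 (2004), 225--294.

\bibitem{GGL} \emph{Entire curves on surfaces of general type}, arXiv:2612.24584.

\bibitem{SMT} \emph{A sharp second main theorem for entire curves on surfaces}, arXiv:2612.40979.

\end{theb ibliography}

\end{document}
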